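\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\HP}{\mathbb{H}P}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\MTSO}{MTSO}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\sign}{sign}
\numberwithin{equation}{section}

\newtheorem{thmL}{Theorem}
\renewcommand{\thethmL}{\Alph{thmL}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Quillen stratification for tautological rings of manifolds}
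\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that, modulo a prime $p$ and up to nilpotent elements, the relations among the Miller--Morita--Mumford classes of any closed connected $d$-manifold are exactly those that hold for finitely many actions of elementary abelian $p$-groups on auxiliary $d$-manifolds. It follows that the mod $p$ tautological ring has Krull dimension at most $d/2$ for odd $p$, that only finitely many reduced rings occur for given $d$ and $p$, and that the reduced ring is finitely generated if $p$ does not divide the Euler characteristic. We apply this to fake projective spaces. We also prove Prigge's conjecture on rational homotopical tautological rings and the $\hat A$-genus.
\end{abstract}

\section{Introduction}

Fix a closed, connected, oriented smooth manifold $M$ of dimension $d\geq 2$ and a field $k$. A smooth oriented $M$-bundle $\pi:E\to B$ has a vertical tangent bundle $T_\pi$, and integration over the fibre gives the \emph{Miller--Morita--Mumford classes}
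\[
\kappa_c=\pi_!\big(c(T_\pi)\big)\in H^{|c|-d}(B;k),\qquad c\in H^{|c|}(B\SO(d);k).
\]
They generate the \emph{tautological ring} $R^*(\pi;k)$. For the universal bundle over $B\Diff^+(M)$ we write $R^*(M;k)$.

\medskip
In high dimensions this ring has been studied almost exclusively for $k=\Q$, with results of three kinds.
\begin{itemize}
\item[(i)] It is finitely generated under hypotheses on $H^*(M;\Q)$, but in general not even its quotient by the nilradical is \cite{Gri,GGRW,RW}.
\item[(ii)] Homotopy theory and the family signature theorem bound its Krull dimension from above \cite{GGRW,RW,Ber}. In this way Prigge showed that the dimension is zero for almost all $M\simeq\HP^2$ \cite{Pri}.
\item[(iii)] Group actions bound its Krull dimension from below \cite{GGRW,RW}.
\end{itemize}
One would like to know whether (iii) is the whole story, that is, whether non-nilpotent tautological classes always come from symmetry. The last section of \cite{Pri} is concerned with this question. The model for an answer is Quillen's theorem that the mod $p$ cohomology of a compact Lie group is detected, up to nilpotents, by its elementary abelian $p$-subgroups \cite{Qui}. Rationally the dimension can exceed the rank of every torus that acts: $\Kdim R^*(S^2\times S^2;\Q)\geq 3$ by \cite[Thm E]{RW}.

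In this paper we prove an analogue of Quillen's theorem for $k=\F_p$. It holds for every manifold and every prime. Let $\cK$ be the free graded commutative $\F_p$-algebra on symbols $\kappa_c$, where $c$ runs through a homogeneous basis of $H^{>d}(B\SO(d);\F_p)$. Let $\Nil(\pi)\subset\cK$ be the ideal of polynomials whose value on $\pi$ is nilpotent, so that $R^*(\pi;\F_p)/\sqrt0=\cK/\Nil(\pi)$. By an \emph{action} $(V,N)$ we mean a smooth, orientation preserving action of an elementary abelian $p$-group $V$ on a closed oriented $d$-manifold $N$. Its Borel construction is an $N$-bundle over $BV$ and defines an ideal $\Nil(V,N)$. Finally, let $r_p$ be the $p$-rank of $\SO(d)$, so $r_p=\lfloor d/2\rfloor$ for odd $p$ and $r_2=d-1$.

\begin{thmL}\label{A}
Let $\pi$ be a smooth oriented $M$-bundle over a connected CW complex. There are finitely many effective actions $(V_i,N_i)$ such that
\[
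\Nil(\pi)=\bigcap_i\Nil(V_i,N_i).
\]
Each $N_i$ is connected, has a fixed point, and has the same characteristic numbers as $M$ modulo $p$. Moreover:
\begin{itemize}
\item[(i)] $\Kdim R^*(\pi;\F_p)\leq r_p$.
\item[(ii)] For given $d$ and $p$, only finitely many ideals $\Nil(\pi)$ occur, and hence only finitely many rings $R^*(M;\F_p)/\sqrt0$.
\item[(iii)] An element of $\cK$ is nilpotent in $R^*(M;\F_p)$ for all $M$ if and only if it is nilpotent for all actions on connected $d$-manifolds.
\item[(iv)] If $p\nmid\chi(M)$, then $R^*(\pi;\F_p)/\sqrt0$ is finitely generated, and its Krull dimension is the largest rank of a $V_i$.
\end{itemize}
\end{thmL}

There is no assumption on the fundamental group or the cohomology of $M$, and $d=4$ is allowed. The manifolds $N_i$ are auxiliary: we do not claim that the actions can be found on $M$ itself. The bound in (i) is attained for odd $p$. For example, $\Kdim R^*(S^2\times S^2;\F_p)=2$ (Remark \ref{sharp}), which is smaller than the rational value.

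The theorem suggests that classical rigidity properties of finite group actions should persist for arbitrary bundles. The next result corresponds to the fact that a periodic diffeomorphism which fixes a disc is the identity.

\begin{thmL}\label{B}
If $\pi$ has a section $\sigma$, then every $\kappa_c\in H^*(B;\F_p)$ is integral over the subring generated by the characteristic classes of $\sigma^*T_\pi$. If $\sigma^*T_\pi$ is trivial, or if $\pi$ is fibre homotopically trivial, then all $\kappa_c$ of positive degree are nilpotent.
\end{thmL}

In particular, let $M$ be aspherical with centreless fundamental group. Then all $\kappa_c$ of positive degree are nilpotent mod $p$ on the classifying space of homotopically trivial diffeomorphisms. The rational vanishing theorem of \cite{HLLRW} assumes a form of the Borel conjecture, which is not needed here. Bustamante's examples \cite{Bus} show that the hypothesis on the centre cannot be dropped for $p=2$.

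For fake projective spaces, the mod $p$ Krull dimension sees the Pontrjagin classes. Part (i) of the next theorem is a version for bundles of Petrie's theorem on torus actions \cite{Pet}.

\begin{thmL}\label{C}
\begin{itemize}
\item[(i)] Let $n\geq2$. Then $\Kdim R^*(\CP^n;\F_p)=n$ for all odd $p\nmid n+1$. If $M\simeq\CP^n$ has $\Kdim R^*(M;\F_p)=n$ for infinitely many $p$, then $M$ has the Pontrjagin classes of $\CP^n$.
\item[(ii)] Let $M\simeq\HP^2$ and $p\geq11$. Then $\Kdim R^*(M;\F_p)\leq3$. Equality holds for $\HP^2$, and it implies that $p$ divides $\hat A(M)$.
\end{itemize}
\end{thmL}

Our last result concerns the rational upper bound $R^*_{h,0}(M)/(I_H\cap R^*_{h,0}(M))$ of \cite{Pri}, which we recall in Section \ref{rational}. Conjecture 5.6 of that paper predicts that it has positive Krull dimension if $M$ is positively rationally elliptic, satisfies Halperin's conjecture and has $\hat A(M)=0$. This is true, and the $\hat A$-genus is only needed in two dimensions.

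\begin{thmL}\label{D}
Let $M$ be simply connected with $\chi(M)\neq0$. If $d\notin\{4,8\}$ or $\hat A(M)=0$, then $\Kdim R^*_{h,0}(M)/(I_H\cap R^*_{h,0}(M))>0$.
\end{thmL}

The proof of Theorem \ref{A} has three steps. Lannes' theory, recalled in Section \ref{prelim}, reduces the problem to ``homotopy actions'' of elementary abelian $p$-groups on $M$. In Section \ref{homotopy} we show that the tangential representations at all homotopy fixed points have the same kernel. This is the main new point, and the only place where the connectedness of $M$ is essential. In Section \ref{segal} we use the Segal conjecture and the equivariant cobordism category to replace a homotopy action by a smooth one, and we deduce Theorems \ref{A} and \ref{B}. Section \ref{fake} contains the proofs of Theorems \ref{C} and \ref{D}.

Smith theory for unstable algebras is due to Dwyer--Wilkerson and Lannes \cite{DW,Lan}. Cyclic group actions were used to detect characteristic classes of topological bundles in \cite{GRW}, and tautological classes of bundles over classifying spaces of compact groups were studied in \cite{Rei}.

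\section{Preliminaries}\label{prelim}

\subsection{Algebraic conventions}

Until Section \ref{rational}, cohomology and cochains have coefficients in $\F_p$, and a \emph{homomorphism} of cohomology rings is a map of unstable algebras over the Steenrod algebra. We put $G=\SO(d)$.

For an elementary abelian $p$-group $V$ we write $H_V=H^*(BV)$ and $P_V=H_V/\sqrt0$. The ring $P_V$ is the symmetric algebra on $V^*$, which lies in degree $2$ for odd $p$ and in degree $1$ for $p=2$. Its field of fractions is denoted by $K_V$.

Let $\cP$ be the total reduced power, or the total square if $p=2$. It descends to $P_V$, where $\cP\lambda=\lambda+\lambda^p$ for $\lambda\in V^*$. The class $q(\xi)$ of an oriented vector bundle with Thom class $U$ is defined by $\cP U=q(\xi)U$.

A representation $\rho:V\to G$ has weights $\lambda\in V^*$, which for odd $p$ are defined up to sign and counted once for each plane. In $P_V$ we have $q(\rho)=\prod(1+\lambda^{p-1})$, so $q(\rho)=1$ only if $\rho$ is trivial. The total Pontrjagin class is $\prod(1+\lambda^2)$ for odd $p$, and the total Stiefel--Whitney class is $\prod(1+\lambda)$ for $p=2$. By unique factorisation, the characteristic classes of $\rho$ in $P_V$ determine its weights, and in particular its kernel.

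\subsection{Lannes' theory}

We use the following two results.
\begin{itemize}
\item[(L1)] An element of an unstable algebra $A$ is nilpotent if and only if it maps to zero in $P_V$ for all $V$ and all homomorphisms $A\to H_V$ \cite{HLS}.
\item[(L2)] Every homomorphism $H^*(BG)\to H_V$ is induced by a representation $V\to G$ \cite{Lan}.
\end{itemize}

Since the base of our bundles is arbitrary, we work with $p$-profinite spaces \cite{Mor}. A space is \emph{$p$-finite} if it has finitely many components and finitely many non-zero homotopy groups, all of which are finite $p$-groups. A \emph{$p$-profinite space} is a pro-object of $p$-finite spaces, and its cochains are the colimit of the cochains of its terms. Every space $X$ has a $p$-profinite completion $\hat X$, and $C^*(\hat X)\simeq C^*(X)$. Pullbacks and tensor products are always derived.
\begin{itemize}
\item[(L3)] For $p$-profinite spaces, $C^*(Y\times_ZY')\simeq C^*(Y)\otimes_{C^*(Z)}C^*(Y')$. This is the Eilenberg--Moore theorem for $p$-finite spaces \cite{Dwy}, followed by a filtered colimit.
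\item[(L4)] If $Y$ is $p$-profinite, then homotopy classes of maps $BV\to Y$ correspond bijectively to homomorphisms $H^*(Y)\to H_V$. The same holds if $Y$ is the $p$-completion of a connected nilpotent space of finite type \cite{Lan,Mor}.
\item[(L5)] Let $Z\to BV$ be a $p$-profinite space such that $H^*(Z)$ is a finitely generated $H_V$-module, and let $\Phi$ be its $p$-profinite space of sections. Then $H^*(\Phi)$ is finite dimensional, and the evaluation $BV\times\Phi\to Z$ induces an isomorphism
\[
K_V\otimes_{H_V}H^*(Z)\cong K_V\otimes H^*(\Phi).
\]
\end{itemize}
Statement (L5) combines the identification of $H^*(\Phi)$ with the functor $\mathrm{Fix}$ applied to $H^*(Z)$ \cite{Lan,Mor} and the algebraic localisation theorem \cite{DW}.

\subsection{Fibre integration and supports}\label{supports}

A representation $\rho$ defines a maximal ideal $\fm_\rho$ of the polynomial ring $K_V\otimes H^*(BG)$, namely the kernel of $c\mapsto c(\rho)$. We say that a $K_V$-linear functional on this ring is \emph{supported} on a finite set of representations if it vanishes on a product of powers of their maximal ideals. By the Chinese remainder theorem, such a functional is uniquely a sum of functionals that are supported at one maximal ideal each. Representations with different kernels have different maximal ideals.

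An action $(V,N)$ has the functional $\Lambda_N(c)=\kappa_c(N)\in K_V$. The localisation theorem (see \cite{AP}) gives
\begin{equation}\label{loc}
\Lambda_N(c)=\sum_{X}\int_X\frac{c(TN|_X)}{e(\nu_X)},
\end{equation}
where $X$ runs through the components of $N^V$ and $e(\nu_X)$ is the equivariant Euler class of the normal bundle. The summand of $X$ is supported on the tangential representation $\rho_X$ at a point of $X$.

\section{Homotopy actions}\label{homotopy}

We call $\pi:E\to B$ \emph{unipotent} if $B$ is connected and $\pi_1(B)$ acts on $H^*(M)$ through a $p$-group. The monodromy group is always finite. The covering of $B$ that corresponds to a Sylow $p$-subgroup has degree prime to $p$, so it induces an injection on cohomology. It is therefore enough to prove Theorems \ref{A}, \ref{B} and \ref{C} for unipotent bundles.

In this section $\pi$ is unipotent and $\varphi:H^*(B)\to H_V$ is a homomorphism. We think of $\varphi$ as a homotopy action of $V$ on $M$, and we define its functional by $\Lambda_\varphi(c)=\varphi(\kappa_c)\in K_V$.

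\subsection{Homotopy fixed points}

\begin{lem}\label{fix}
There are a finite dimensional unstable algebra $F=\prod_\alpha F_\alpha$, with connected factors $F_\alpha$, and a homomorphism $\eta:H^*(E)\to H_V\otimes F$ extending $\varphi$, with the following properties. Here $\psi_\alpha:H^*(E)\to H_V$ is the composite of $\eta$ with the projection $F\to F_\alpha^0=\F_p$.
\begin{itemize}
\item[(a)] There is a $K_V$-linear map $\int:K_V\otimes F\to K_V$ with $\int\eta(a)=\varphi(\pi_!a)$ in $K_V$.
\item[(b)] The composite $H^*(E)\to H_V\otimes F\to F$ factors through the restriction to $H^*(M)$.
\item[(c)] For all $\alpha,\beta$ there is a homomorphism $H^*(E\times_BE)\to H_V$ that restricts to $\psi_\alpha$ and $\psi_\beta$ along the two projections.
\item[(d)] If $\sigma$ is a section of $\pi$, then $\varphi\circ\sigma^*$ is one of the $\psi_\alpha$.
\item[(e)] If $H^*(E)\to H^*(M)$ is onto, then $\eta$ induces an isomorphism $K_V\otimes_{H^*(B)}H^*(E)\cong K_V\otimes F$.
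\end{itemize}
\end{lem}

\begin{proof}
The local systems $\mathcal H^j(M)$ are iterated extensions of trivial ones. So the derived pushforward $R\pi_*\F_p$ has a finite filtration whose quotients are shifts of the constant sheaf, the last one being $\mathcal H^d(M)=\F_p$. Taking sections gives a finite filtration of the $C^*(B)$-module $C^*(E)$ whose quotients are shifts of $C^*(B)$. The projection onto the last quotient induces $\pi_!$. Induction along the filtration shows that
\begin{equation}\label{bc}
C^*(B')\otimes_{C^*(B)}C^*(E)\simeq C^*(B'\times_BE)
\end{equation}
for every map $B'\to B$.

By (L4), $\varphi$ is induced by a map $BV\to\hat B$. Put $Z=BV\times_{\hat B}\hat E$. By (L3) we have $C^*(Z)\simeq C^*(BV)\otimes_{C^*(B)}C^*(E)$. Hence $H^*(Z)$ is a finitely generated $H_V$-module, and $\pi_!$ extends to an $H_V$-linear map $H^*(Z)\to H_V$. Let $\Phi$ be the space of sections of $Z$, let $F=H^*(\Phi)$, and let $\eta$ be induced by $BV\times\Phi\to Z\to\hat E$. The algebra $F^0$ satisfies $x^p=x$, so $F$ is a product of connected algebras. Now (a) follows from (L5). So does (e), because in that case $C^*(E)$ is a free $C^*(B)$-module.

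By (L3) and \eqref{bc}, the fibre of $Z\to BV$ has cohomology $H^*(M)$. Evaluation at the base point of $BV$ maps $\Phi$ to this fibre, which proves (b).

By (L4) for the trivial group, each projection $F\to F_\alpha^0$ is induced by a point of $\Phi$. Two points of $\Phi$ define a map $BV\to\hat E\times_{\hat B}\hat E$, and the target has cohomology $H^*(E\times_BE)$ by (L3) and \eqref{bc}. This proves (c). Finally, a section of $\pi$ defines a point of $\Phi$, which proves (d).
\end{proof}

By (L2), the homomorphism $c\mapsto\psi_\alpha(c(T_\pi))$ is induced by a representation $\rho_\alpha:V\to G$. It plays the role of the tangential representation at the component $\alpha$ of the fixed set.

\subsection{The kernel of a homotopy action}

If a finite order diffeomorphism of a connected manifold has trivial derivative at one fixed point, then it has trivial derivative at all of them. The following lemma is the homotopical form of this fact.

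\begin{lem}\label{two}
Let $V$ have order $p$, and let $\sigma_0,\sigma_1$ be sections of $\pi$. Let $\rho_j$ be a representation inducing $c\mapsto\varphi(c(\sigma_j^*T_\pi))$. If $\rho_0$ is trivial, then so is $\rho_1$.
\end{lem}

\begin{proof}
Let $U_j\in H^d(E)$ be the Thom class of a fibrewise tubular neighbourhood of $\sigma_j$. It satisfies
\begin{equation}\label{thom}
\pi_!U_j=1,\qquad U_j\cdot a=U_j\cdot\pi^*\sigma_j^*a,\qquad \cP U_j=U_j\cdot\pi^*q(\sigma_j^*T_\pi)
\end{equation}
for all $a\in H^*(E)$. Write $P_V=\F_p[t]$, and let $\bar U_j$ be the image of $\eta(U_j)$ in $\F_p[t]\otimes F$.

Since $q(\rho_0)=1$, we have $\cP\bar U_0=\bar U_0$. Let $t^m\otimes b$ be the term of $\bar U_0$ with the highest power of $t$. Then the term of $\cP\bar U_0$ with the highest power of $t$ is $t^{pm}\otimes\cP b$, which is non-zero. So $m=0$, and $\bar U_0=1\otimes u$ for some $u\in F^d$. We have $u\neq0$, because $\int\bar U_0=1$ by Lemma \ref{fix}(a).

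As $M$ is connected, $U_0$ and $U_1$ restrict to the same class in $H^d(M)$. By Lemma \ref{fix}(b), the constant term of $\bar U_1$ is therefore also $u$. Choose $\alpha$ such that $u$ has a non-zero component in $F_\alpha$. Then both $\bar U_0$ and $\bar U_1$ have non-zero image in the local ring $K_V\otimes F_\alpha$.

By \eqref{thom}, the element $\eta(c(T_\pi))-c(\rho_j)$ annihilates $\bar U_j$ for every $c\in H^*(BG)$. So it is not a unit of this local ring, which means that $c(\rho_\alpha)=c(\rho_j)$ in $K_V$. This holds for $j=0$ and for $j=1$. Hence $\rho_0$ and $\rho_1$ have the same characteristic classes.
\end{proof}

\begin{prop}\label{kernel}
The functional $\Lambda_\varphi$ is supported on the representations $\rho_\alpha$, and these all have the same kernel.
\end{prop}

\begin{proof}
By Lemma \ref{fix}(a), $\Lambda_\varphi$ factors through the algebra map $K_V\otimes H^*(BG)\to\prod_\alpha K_V\otimes F_\alpha$. The ideal $\fm_{\rho_\alpha}$ maps into the nilpotent maximal ideal of the factor $\alpha$. This proves the first claim.

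Let $C\subset\ker\rho_\alpha$ be a subgroup of order $p$, and let $\beta$ be another index. The pullback of $\pi$ to $E\times_BE$ is unipotent and has two tautological sections. Apply Lemma \ref{two} to this bundle and to the homomorphism $H^*(E\times_BE)\to H_V\to H_C$ given by Lemma \ref{fix}(c). The two representations in the lemma have the characteristic classes of $\rho_\alpha|_C$ and $\rho_\beta|_C$. Hence $C\subset\ker\rho_\beta$.
\end{proof}

\section{Interaction with the Segal conjecture}\label{segal}

\subsection{From homotopy actions to smooth actions}

Let $\mathcal U$ be a countably infinite sum of copies of the real regular representation of $V$. Let $\Gr_d$ be the Grassmannian of oriented $d$-planes in $\mathcal U$, and $\gamma$ its tautological bundle. The $V$-space $\Gr_d$ classifies equivariant oriented vector bundles of rank $d$.

We denote by $\MT_d$ the genuine $V$-spectrum $\Gr_d^{-\gamma}$. The inclusion $\mathcal U^V\subset\mathcal U$ identifies its underlying spectrum with the Madsen--Tillmann spectrum $\MTSO(d)$, carrying the trivial action. So its homotopy fixed points are the function spectrum $F(BV_+,\MTSO(d))$.

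The Pontrjagin--Thom construction associates to an action $(V,N)$ a class $[N]\in\pi_0(\MT_d^V)$. Its image in $[\Sigma^\infty BV_+,\MTSO(d)]$ is the Madsen--Tillmann map of the Borel construction. We need two theorems.

\begin{thm}[Carlsson \cite{Car}, May--Snaith--Zelewski \cite{MSZ}]\label{MSZ}
Let $V$ be a finite $p$-group, let $\Pi$ be a compact Lie group, and let $B_V\Pi$ be the classifying $V$-space of equivariant principal $\Pi$-bundles. Then the map $(\Sigma^\infty B_V\Pi_+)^V\to F(BV_+,\Sigma^\infty B\Pi_+)$ is an equivalence after $p$-completion.
\end{thm}

\begin{thm}[Galatius--Sz\H{u}cs \cite{GS}]\label{GS}
Let $\mathcal C$ be the category of closed oriented $(d-1)$-dimensional $V$-manifolds and oriented $V$-cobordisms. The Pontrjagin--Thom construction induces an equivalence $\Omega B\mathcal C\simeq\Omega^\infty(\MT_d^V)$.
\end{thm}

\begin{prop}\label{realise}
For every homomorphism $\varphi:H^*(B)\to H_V$ there is an action $(V,N)$, with $N$ not necessarily connected, such that $\varphi(\kappa_c)=\kappa_c(N)$ for all $c$. For given $V$ and $d$, only finitely many functionals $\Lambda_N$ occur.
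\end{prop}

\begin{proof}
The bundle $\pi$ defines a map $B\to\Omega^\infty\MTSO(d)$. Under it, the class corresponding to $c$ by the Thom isomorphism pulls back to $\kappa_c$ \cite{GMTW}. The map lands in a component $Y$, which is a simple space of finite type. By (L4), the composite $H^*(Y)\to H^*(B)\to H_V$ is induced by a map $BV\to Y^\wedge_p$. Its adjoint is a map of spectra
\[
y:\Sigma^\infty BV_+\longrightarrow\MTSO(d)^\wedge_p
\]
that pulls back the class of $c$ to $\varphi(\kappa_c)$.

We claim that $\MT_d^V$ has finitely generated homotopy groups, and that $\MT_d^V\to F(BV_+,\MTSO(d))$ is an equivalence after $p$-completion. The sphere bundle of $\gamma$ is equivariantly equivalent to $\Gr_{d-1}$, and over it $\gamma$ splits off a trivial line. This gives a cofibre sequence of $V$-spectra
\[
\Sigma^{-1}\MT_{d-1}\longrightarrow\MT_d\longrightarrow\Sigma^\infty(\Gr_d)_+ .
\]
The third term has both properties: the first by the tom Dieck splitting, and the second by Theorem \ref{MSZ}. So does $\MT_1\simeq S^{-1}$, and the claim follows by induction on $d$. Therefore $y$ is congruent modulo $p$ to the image of an element of $\pi_0(\MT_d^V)$.

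Next, the group $\pi_0(\MT_d^V)=\pi_1(B\mathcal C,\emptyset)$ is generated by the classes $[N]$. Indeed, every cobordism $X:P\to Q$ has a mirror image $\bar X:Q\to P$. So for each object $P$ in the component of $\emptyset$ we can choose a cobordism $W_P:\emptyset\to P$. The fundamental group is generated by the loops $W_Q^{-1}XW_P$, and
\[
W_Q^{-1}XW_P=(\bar W_QW_Q)^{-1}(\bar W_QXW_P)
\]
is a difference of two closed $V$-manifolds. Since $-[N]\equiv(p-1)[N]$ modulo $p$, we can find a single action with $y\equiv[N]$ modulo $p$.

A multiple of $p$ induces zero on mod $p$ cohomology, so $\varphi(\kappa_c)=\kappa_c(N)$. For the same reason $\Lambda_N$ depends only on the class of $N$ in the finite group $\pi_0(\MT_d^V)/p$.
\end{proof}

This proposition does not bound the Krull dimension, because a group of arbitrarily large rank can act effectively with fixed points on a disconnected manifold. Proposition \ref{kernel} removes this difficulty.

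\begin{prop}\label{connected}
Let $\pi$ be unipotent and let $\varphi:H^*(B)\to H_V$ be a homomorphism. There are a subgroup $V_0\subset V$ and an effective action $(V/V_0,N)$ on a connected manifold with a fixed point such that
\[
\varphi(\kappa_c)=\kappa_c(N)\in P_{V/V_0}\subset P_V\qquad\text{for all }c.
\]
If $\Lambda_\varphi\neq0$, then $V_0$ is the common kernel of the $\rho_\alpha$.
\end{prop}

\begin{proof}
If $\Lambda_\varphi=0$, take $V_0=V$ and $N=M$. Otherwise $F\neq0$, and we let $V_0$ be the common kernel from Proposition \ref{kernel}. Let $(V,N')$ be an action as in Proposition \ref{realise}. For a subgroup $W\subset V$, let $N_W$ be the union of those components of $N'$ that contain a fixed point and on which $V$ acts with kernel $W$. By \eqref{loc},
\[
\Lambda_\varphi=\sum_W\Lambda_{N_W}.
\]
On a connected manifold, the kernel of an action equals the kernel of the tangential representation at any fixed point. So $\Lambda_{N_W}$ is supported on representations with kernel $W$, while $\Lambda_\varphi$ is supported on representations with kernel $V_0$. By Section \ref{supports} it follows that $\Lambda_\varphi=\Lambda_{N_{V_0}}$.

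If $V_0=V$, then $\Lambda_\varphi$ vanishes in degrees above $d$, and we again take $N=M$. Otherwise the non-trivial group $V/V_0$ acts effectively on each component of $N_{V_0}$, so each component contains a free orbit. Let $N$ be the equivariant connected sum of the components along free orbits. This does not change a neighbourhood of the fixed set, so $\Lambda_N=\Lambda_{N_{V_0}}$ by \eqref{loc}.
\end{proof}

\subsection{The stratification}

\begin{lem}\label{finite}
Let $(V,N)$ be an effective action on a connected manifold with $p\nmid\chi(N)$. Then $P_V$ is a finite module over the subalgebra generated by the $\kappa_c(N)$.
\end{lem}

\begin{proof}
Since $e(TN|_X)=e(TX)e(\nu_X)$, formula \eqref{loc} gives $\kappa_{ec}(N)=\sum_X\chi(X)\,c(\rho_X)$ in $P_V$. In particular $\sum_X\chi(X)\equiv\chi(N)$ modulo $p$.

Let $v\in V\otimes\bar\F_p$ be non-zero. Each $\rho_X$ is faithful, so one of its weights does not vanish at $v$. Hence the finitely many points $c\mapsto c(\rho_X)(v)$ of the affine space $\operatorname{Spec}(H^*(BG)\otimes\bar\F_p)$ differ from the origin. Choose $c\in H^{>0}(BG)\otimes\bar\F_p$ that takes the value $1$ at each of them. Then $\kappa_{ec}(N)(v)=\chi(N)\neq0$. So the origin is the only common zero of the tautological classes of positive degree, and the lemma follows from the graded Nullstellensatz.
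\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We may assume that $\pi$ is unipotent. By (L1), $\Nil(\pi)$ is the intersection over all $\varphi$ of the kernels of the maps $\cK\to P_V$. By Proposition \ref{connected}, each kernel has the form $\Nil(V/V_0,N)$ for an effective action on a connected manifold with a fixed point. Taking $c$ of degree $d$ shows that $N$ has the characteristic numbers of $M$ modulo $p$.

The tangential representation at a fixed point is faithful, so $V/V_0$ has rank at most $r_p$. By Proposition \ref{realise}, only finitely many ideals arise from actions of such groups, and this finite set depends only on $d$ and $p$. This proves the main statement and (ii). Part (iii) follows, since every action defines a bundle.

We have now embedded $R^*(\pi;\F_p)/\sqrt0$ in the finite product $\prod_iP_{V_i}$. Every prime ideal contains the kernel of the map to some factor. The quotient by that kernel is a domain of transcendence degree at most $r_p$, which gives (i).

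If $p\nmid\chi(M)$, then $p\nmid\chi(N_i)$ for all $i$. By Lemma \ref{finite}, $\prod_iP_{V_i}$ is a finite module over $R^*(\pi;\F_p)/\sqrt0$. So the latter is finitely generated by the Artin--Tate lemma, and the two rings have the same Krull dimension. This is (iv).
\end{proof}

\begin{rem}\label{sharp}
If $p\nmid\chi(M)$ and $V$ acts effectively on $M$ itself, preserving the orientation, then Lemma \ref{finite} gives $\Kdim R^*(M;\F_p)\geq\operatorname{rank}V$. Hence $\Kdim R^*(M;\F_p)=d/2$ whenever $p$ is odd, $p\nmid\chi(M)$, and a torus of rank $d/2$ acts effectively on $M$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\pi$ be unipotent with a section $\sigma$, and fix $c$. For a homomorphism $\varphi$, let $\rho$ be a representation inducing the classes $\varphi(c'(\sigma^*T_\pi))$ for $c'\in H^*(BG)$. By Lemma \ref{fix}(d) we can take $\rho$ to be one of the $\rho_\alpha$. Proposition \ref{connected} then shows that
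\begin{equation}\label{inflated}
\varphi(\kappa_c)\in P_{V/\ker\rho}.
\end{equation}
The weights of $\rho$ generate this ring, and they are integral over the characteristic classes of $\rho$. So there is a monic homogeneous polynomial $Q$ with coefficients in $H^*(BG)$ such that $Q(\kappa_c)$ maps to zero in $P_V$, where the coefficients are evaluated on $\sigma^*T_\pi$.

Up to isomorphism there are only finitely many triples $(V/\ker\rho,\ \rho,\ \varphi(\kappa_c))$, so finitely many polynomials $Q$ suffice for all $\varphi$. By (L1), their product takes a nilpotent value on $\kappa_c$. A power of this product is an equation of integral dependence. If $\sigma^*T_\pi$ is trivial and $|c|>d$, this equation says that $\kappa_c$ is nilpotent.

Now let $E\simeq B\times M$ over $B$, and let $\sigma$ correspond to a point of $M$. Its Thom class $U$ satisfies $\pi_!(U\cdot a)=\sigma^*a$ for all $a$. By Poincar\'e duality for $M$, this forces $U=1\times\omega$, where $\omega\in H^d(M)$ is the orientation class. So $\cP U=U$, and \eqref{thom} gives $q(\sigma^*T_\pi)=1$. Hence $\rho$ is trivial for every $\varphi$, and the claim follows from \eqref{inflated} and (L1).
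\end{proof}

\section{Fake projective spaces and the $\hat A$-genus}\label{fake}

\subsection{Mod $p$ tautological rings}

Let $p$ be odd. Suppose that $H^*(M)=\F_p[x]/(x^{n+1})$ with $p\nmid n+1$, and that $M$ is oriented by $x^n$. For a unipotent bundle the monodromy is then trivial. If $x$ transgresses to $z$, then $(n+1)x^nz=0$ in the Serre spectral sequence, so $z=0$. Hence
\[
H^*(E)=H^*(B)[x]/(f)
\]
for a monic polynomial $f$ of degree $n+1$. The Euler class $e(T_\pi)$ is the restriction of the diagonal class. It is thus the sum of the products of dual basis elements for the pairing $\pi_!(ab)$, and this sum is $f'(x)$.

By Lemma \ref{fix}(e), a homomorphism $\varphi$ splits $f$ over $P_V$. Its roots are the elements $x_\alpha=\psi_\alpha(x)$, and
\begin{equation}\label{euler}
e(\rho_\alpha)=f'(x_\alpha).
\end{equation}
By the proof of Theorem \ref{A}, if $\Kdim R^*(M;\F_p)\geq r>0$, then there is a $\varphi$ such that the weights of each $\rho_\alpha$ span a space of dimension at least $r$.

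\begin{proof}[Proof of Theorem \ref{C}(i)]
The statement about $\CP^n$ is a case of Remark \ref{sharp}. Let $M\simeq\CP^n$ have Krull dimension $n$ at an odd prime $p\nmid n+1$, and choose $\varphi$ as above.

Each $\rho_\alpha$ has $n$ linearly independent weights. By \eqref{euler}, $f$ has $n+1$ distinct roots $x_0,\dots,x_n\in V^*$, and the weights of $\rho_i$ are proportional to the differences $x_i-x_j$. So their squares are $\mu_{ij}(x_i-x_j)^2$ for scalars $\mu_{ij}$ with $\prod_{j\neq i}\mu_{ij}=1$.

Since $p_1(T_\pi)$ is a polynomial in $x$, we have $p_1(\rho_i)\equiv p_1(\rho_k)$ modulo $x_i-x_k$. The forms $x_i-x_j$ with $j\neq i,k$ remain independent modulo $x_i-x_k$. Therefore $\mu_{ij}=\mu_{kj}$, and we call this number $\mu_j$. The equations $\prod_{j\neq i}\mu_j=1$ show that all $\mu_j$ are equal to a scalar $\mu$ with $\mu^n=1$.

The total Pontrjagin class of $T_\pi$ now agrees with $\prod_j(1+\mu(x-x_j)^2)$ at every root of $f$, and hence in $P_V[x]/(f)$. Reducing modulo $V^*$ gives
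\[
p(M)\equiv(1+\mu x^2)^{n+1}\pmod p .
\]
Write $p_1(M)=Px^2$. If this congruence holds for infinitely many $p$, then $P^n=(n+1)^n$. The case $P=-(n+1)$ requires $n$ to be even, and it then contradicts the homotopy invariance of $p_1$ modulo $4$. So $P=n+1$. Hence $\mu=1$ for all these primes, and $p(M)=(1+x^2)^{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(ii)]
The maximal torus of $\mathrm{Sp}(3)$ contains a subgroup $(\Z/p)^3$ that acts effectively on $\HP^2$, so the Krull dimension for $\HP^2$ is at least $3$ by Remark \ref{sharp}. Now let $M\simeq\HP^2$, and write $p_1(M)=Px$ and $p_2(M)=P'x^2$. The signature theorem gives
\begin{equation}\label{sig}
7P'-P^2=45,\qquad\text{and hence}\qquad \hat A(M)=\frac{P^2-4}{896}.
\end{equation}
Suppose that the weights of each $\rho_\alpha$ span a space of dimension $r\geq3$. We show that $r=3$ and $P^2\equiv4\pmod p$. The roots $x_0,x_1,x_2$ of $f$ are quadratic forms, and we distinguish three cases.

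If $x_0=x_1\neq x_2$, then $e(\rho_2)=(x_2-x_0)^2$. This forces $r\leq2$.

If all roots coincide, then there is a single representation $\rho$, and $e(\rho)=0$. So $\rho$ has three independent weights $w_1,w_2,w_3$ and a trivial summand of dimension two. Write $\Lambda_\varphi=\Lambda_N$ as in Proposition \ref{connected}. Only fixed components with the weights of $\rho$ contribute to \eqref{loc}, and these are surfaces. Hence
\[
\Lambda_\varphi(c)=\sum_{j=1}^3k_j\,\frac{\partial}{\partial w_j}\Big(\frac{c(\rho)}{w_1w_2w_3}\Big)
\]
for every polynomial $c$ in the Pontrjagin classes, where $k_j\in\F_p$ is the total degree of the normal line bundles of weight $w_j$. From $\Lambda_\varphi(1)=0$ we get $k_1=k_2=k_3=0$. So the Pontrjagin numbers of $M$ vanish modulo $p$, which contradicts \eqref{sig}.

The roots are therefore distinct. By \eqref{euler}, each $x_i-x_j$ is a product of two linear forms, and the weights of $\rho_i$ are proportional to the factors of $(x_i-x_j)(x_i-x_k)$. We cannot have $r=4$, since $x_j-x_k$ would then have rank four. So $r=3$, and the differences are three distinct singular members of a pencil of conics without a common singular point. Over $\bar\F_p$ there are two possibilities. Either the conics share a line, and $x_i-x_j=\ell\cdot(m_i-m_j)$, or they can be diagonalised simultaneously, and $x_i-x_j=y_i^2-y_j^2$ with $y_0,y_1,y_2$ independent. In both cases
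\begin{equation}\label{p1}
p_1(\rho_i)-p_1(\rho_j)=P\,(x_i-x_j).
\end{equation}

In the first case, the three squares $(m_i-m_j)^2$ are linearly independent modulo $\ell$. The square $(m_0-m_2)^2$ occurs in $p_1(\rho_0)$ but not in $p_1(\rho_1)$, which contradicts \eqref{p1}.

In the second case, the squares of the weights of $\rho_i$ are $\mu_{ij}^\pm(y_i\pm y_j)^2$. Compare coefficients in \eqref{p1}, with $\{i,j,k\}=\{0,1,2\}$. The coefficient of $y_iy_k$ gives $\mu^+_{ik}=\mu^-_{ik}$. The coefficient of $y_k^2$ shows that this number depends only on $k$, and we call it $\mu_k$. The coefficient of $y_i^2$ gives $P=2(\mu_j+\mu_k-\mu_i)$. Hence all $\mu_k$ are equal to a scalar $\mu$, and $P=2\mu$. The weights are thus those of the linear action on $\HP^2$ multiplied by $\sqrt\mu$, so that $P'=7\mu^2$. Now \eqref{sig} gives $\mu^2=1$. Therefore $P^2\equiv4\pmod p$, and $p$ divides $\hat A(M)$.
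\end{proof}

\subsection{Homotopical tautological rings}\label{rational}

We now use rational coefficients, and we let $d=2n$. The ring $R^*_{h,0}(M)$ is generated by the classes $\kappa_c$ in the cohomology of a space $B\mathrm{hAut}_0(TM)^{e=e^{\mathrm{fw}}}$. This space classifies $M$-fibrations with trivial fibre transport, together with an oriented vector bundle of rank $d$ on the total space. The bundle is required to extend $TM$ and to have the fibrewise Euler class as its Euler class. The ideal $I_H$ is generated by the classes $\kappa_{L_k}$ with $4k>d$.

Rationally, this space classifies fibrations with trivial fibre transport together with extensions of the classes $p_1(M),\dots,p_{n-1}(M)$ to the total space \cite[Lemma 3.5]{Pri}. We only use the trivial fibration over $K(\Q,2)$. Let $|t|=2$, and choose classes
\[
p_1,\dots,p_{n-1}\in\Q[t]\otimes H^*(M),\qquad |p_k|=4k,
\]
that reduce to the Pontrjagin classes of $M$. Put $e=\chi(M)\omega$, where $\omega$ is the orientation class, so that $p_n=e^2=0$. Such a choice defines a ring map from the cohomology of the classifying space to $\Q[t]$, with $\kappa_c\mapsto\int_Mc$.

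\begin{proof}[Proof of Theorem \ref{D}]
Since $\chi(M)\neq0$, the dimension is even. For $M=S^2$ the quotient ring surjects onto $H^*(B\SO(3))$, so we assume $n\geq2$. It suffices to choose the $p_k$ such that $\int_ML_k=0$ for $4k>d$, and such that some $\kappa_c$ of positive degree has non-zero image. The quotient ring then maps onto a graded subring of $\Q[t]$ other than $\Q$, and so has positive dimension. Three cases cover the hypotheses.

\smallskip
\emph{Case 1: $\sign(M)=0$.} This includes odd $n$, and $d=4$ with $\hat A(M)=0$. Take the total Pontrjagin class to be $p(M)(1+t^2)$. It has no terms $p_k$ with $k\geq n$; for $n=2$ this uses $p_1(M)=0$. By multiplicativity, $\int_ML=\sign(M)\cdot t/\tanh t=0$. On the other hand $\kappa_{ep_1}\mapsto\chi(M)t^2\neq0$.

\smallskip
\emph{Case 2: $\sign(M)\neq0$ and $n=2j$ with $j\geq3$.} Choose $x\in H^n(M)$ with $x^2\neq0$. Put
\[
p_{j-1}=p_{j-1}(M)+t^{j-2}x,\qquad p_k=a_kt^{2k-n}\omega\quad\text{for }j<k<n,
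\]
and $p_k=p_k(M)$ for the remaining $k$. Each $p_k$ lies in $\Q[t]\otimes H^{>2k}(M)$. The same then holds for $L_k$, so $L_k=0$ for $k\geq n$. The coefficient of $p_k$ in $L_k$ is non-zero, so we can choose the $a_k\in\Q$ successively such that $\int_ML_k=0$ for $j<k<n$. Finally, $\kappa_{p_{j-1}^2}\mapsto t^{2j-4}\int_Mx^2\neq0$.

\smallskip
\emph{Case 3: $d=8$ and $\hat A(M)=0$.} Put $v=p_1(M)/2$. The hypothesis says that $p_2(M)=7v^2$. Let the circle act on $\HP^2$ by the scalar matrices $\mathrm{diag}(z,z,z)\in\mathrm{Sp}(3)$. The equivariant cohomology ring is $\Q[t,u]/(u^3)$, where $u$ is normalised such that $p_1(\HP^2)=2u$ and $p_2(\HP^2)=7u^2$. The equivariant Euler class is $3u^2$, so the equivariant class $p_4$ vanishes. The equivariant class $p_1$ is $2u+at^2$, where $a\neq0$ is the sum of the squares of the weights at a fixed point. By the family signature theorem, the coefficient of $u^2$ in the equivariant class $L_k$ vanishes for $k>2$.

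Let $p_1,p_2,p_3$ be the images of the equivariant Pontrjagin classes under the ring map
\[
\Q[t,u]/(u^3)\longrightarrow\Q[t]\otimes H^*(M),\qquad u\longmapsto v .
\]
They reduce to the Pontrjagin classes of $M$. We have $\int_ML_k=0$ for $k>2$, and $\kappa_{ep_1}\mapsto a\chi(M)t^2\neq0$.
\end{proof}

\begin{rem}
Cases 1 and 3 only use the values of the Pontrjagin classes, and not the existence of a manifold realising them. They therefore also explain the computer observation in \cite[Section 5.2]{Pri} that the fibre dimension is positive along the two curves $L_2=0$ and $\hat A_2=0$. Theorem \ref{D} concerns the homotopical upper bound and makes no claim about $R^*(M;\Q)$ itself.
\end{rem}

\begin{thebibliography}{HLLRW}
\small
\bibitem[AP]{AP} C. Allday and V. Puppe, \emph{Cohomological methods in transformation groups}, Cambridge Univ. Press, 1993.
\bibitem[Ber]{Ber} A. Berglund, Characteristic classes for families of bundles, \emph{Selecta Math.} 28 (2022).
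\bibitem[Bus]{Bus} M. Bustamante, Aspherical manifolds with nonvanishing tautological classes, arXiv:2609.06345.
\bibitem[Car]{Car} G. Carlsson, Equivariant stable homotopy and Segal's Burnside ring conjecture, \emph{Ann. of Math.} 120 (1984).
\bibitem[Dwy]{Dwy} W. G. Dwyer, Strong convergence of the Eilenberg--Moore spectral sequence, \emph{Topology} 13 (1974).
\bibitem[DW]{DW} W. G. Dwyer and C. W. Wilkerson, Smith theory and the functor $T$, \emph{Comment. Math. Helv.} 66 (1991).
\bibitem[GGRW]{GGRW} S. Galatius, I. Grigoriev and O. Randal-Williams, Tautological rings for high-dimensional manifolds, \emph{Compos. Math.} 153 (2017).
\bibitem[GMTW]{GMTW} S. Galatius, I. Madsen, U. Tillmann and M. Weiss, The homotopy type of the cobordism category, \emph{Acta Math.} 202 (2009).
\bibitem[GRW]{GRW} S. Galatius and O. Randal-Williams, Algebraic independence of topological Pontryagin classes, arXiv:2208.11507.
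\bibitem[GS]{GS} S. Galatius and G. Sz\H{u}cs, The equivariant cobordism category, \emph{J. Topol.} 14 (2021).
\bibitem[Gri]{Gri} I. Grigoriev, Relations among characteristic classes of manifold bundles, \emph{Geom. Topol.} 21 (2017).
\bibitem[HLLRW]{HLLRW} F. Hebestreit, M. Land, W. L\"uck and O. Randal-Williams, A vanishing theorem for tautological classes of aspherical manifolds, \emph{Geom. Topol.} 25 (2021).
\bibitem[HLS]{HLS} H.-W. Henn, J. Lannes and L. Schwartz, The categories of unstable modules and unstable algebras over the Steenrod algebra modulo nilpotent objects, \emph{Amer. J. Math.} 115 (1993).
\bibitem[Lan]{Lan} J. Lannes, Sur les espaces fonctionnels dont la source est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire, \emph{Publ. Math. IH\'ES} 75 (1992).
\bibitem[MSZ]{MSZ} J. P. May, V. P. Snaith and P. Zelewski, A further generalization of the Segal conjecture, \emph{Quart. J. Math. Oxford} 40 (1989).
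\bibitem[Mor]{Mor} F. Morel, Ensembles simpliciaux profinis et interpr\'etation g\'eom\'etrique du foncteur $T$, \emph{Bull. Soc. Math. France} 124 (1996).
\bibitem[Pet]{Pet} T. Petrie, Torus actions on homotopy complex projective spaces, \emph{Invent. Math.} 20 (1973).
\bibitem[Pri]{Pri} N. Prigge, Tautological rings of fake quaternionic spaces, arXiv:2304.13825.
\bibitem[Qui]{Qui} D. Quillen, The spectrum of an equivariant cohomology ring I, II, \emph{Ann. of Math.} 94 (1971).
\bibitem[RW]{RW} O. Randal-Williams, Some phenomena in tautological rings of manifolds, \emph{Selecta Math.} 24 (2018).
\bibitem[Rei]{Rei} J. Reinhold, Tautological classes and smooth bundles over $BG$, \emph{Proc. Amer. Math. Soc.} 147 (2019).
\end{thebibliography}

\end{document}
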